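\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,array,longtable,booktabs,hyperref}
\usepackage[letterpaper,margin=1.1in]{geometry}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\e{\varepsilon}
\def\p{\mathbf p}
\def\kk{\mathbf k}
\def\rr{\mathbf r}
\def\M{\mathbf M}
\def\N{\mathbf N}
\def\h{\mathsf h}
\def\fe{\mathfrak e}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cI{\mathcal I}\def\cJ{\mathcal J}
\def\cK{\mathcal K}\def\cP{\mathcal P}\def\cQ{\mathcal Q}\def\cR{\mathcal R}
\def\cV{\mathcal V}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\curl}{curl}
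\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Large-flux dynamics of giant magnetic vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper concerns the motion of type-I vortices in the quartic Abelian Higgs model in $1+2$ dimensions as the flux $n\to\infty$. No symmetry is assumed. For every $0<\beta<1$ we prove that, on lengths $n^{1/2}$ and times $n^{3/4}$, a well-prepared magnetic core moves as an incompressible inviscid drop. Its mass density is $\beta$ and its surface tension is the constant $s_\beta$ in the static energy expansion of Avadanei and Schlag. The convergence has an algebraic rate and holds as long as the drop stays smooth. We treat two further regimes. At relativistic speeds the limit is a Maxwell field confined to a moving bag, which is Christodoulou's hard-phase fluid. For the dissipative Ginzburg--Landau equations it is the Hele-Shaw flow with surface tension. The key steps are a square completion of Bogomolny type which is sharp on the normal-to-superconducting layer, and virial identities which reduce the stress tensor to the capillary stress up to a quadratic error.
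\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Ginzburg--Landau vortex of large flux $n$ consists of a normal core with an almost constant magnetic field, enclosed by a thin wall. This description goes back to Hakim, Lema\^itre, and Mallick \cite{HLM} and to Bolognesi's wall vortex \cite{Bol}, and it was developed further by Dumitrescu and Gaikwad \cite{DG}. Avadanei and Schlag \cite{AS} proved it for static, axially symmetric minimizers with coupling $0<\beta<4$. In our normalization the energy of these vortices is
\begin{equation}\label{eq:static}
2\pi\sqrt\beta\,n+2\pi R\,s_\beta+O(1),\qquad R=\sqrt2\,\beta^{-1/4}n^{1/2},
\end{equation}
where $s_\beta$ is the energy of the planar layer of Chapman, Howison, McLeod, and Ockendon \cite{CHMO}. For $\beta<1$ and without symmetry, Cosenza, Goldman, and Zilio \cite{CGZ} showed that the static energy $\Gamma$-converges to a multiple of the perimeter. Their constant is defined implicitly, and they conjecture that the optimal layer is one-dimensional.

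The wall picture suggests much more than a formula for the energy. The wall should move, and its tension should drive the motion. The rigorous results on magnetic vortex dynamics in \cite{Stuart,GS2,CJ} keep the flux fixed, so that no wall is present. For the dissipative equations, free boundary problems were derived formally by Keller \cite{Keller}, Dorsey \cite{Dorsey}, and Chapman \cite{Chapman}. Bronsard and Stoth \cite{BS} justified the leading-order Stefan problem, which contains no surface tension, under cylindrical symmetry. Here we derive the law of motion of the wall for arbitrary smooth shapes, for both the relativistic and the dissipative equations, throughout the type-I range.

We consider straight strings, that is, fields $(\phi,A)$ on $\RR^{1+2}$. Write $D_j=\partial_j-iA_j$, $D=(D_1,D_2)$, $D_t=D_0$, $(x_1,x_2)^\perp=(-x_2,x_1)$, and
\[
B=\partial_1A_2-\partial_2A_1,\quad E_j=\partial_tA_j-\partial_jA_0,\quad U=E^\perp,\quad J_j=\im(\bar\phi D_j\phi),\quad J=(J_1,J_2).
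\]
Put $\rho=|\phi|$, $w=1-\rho^2$, and $V=\frac\beta2w^2$. The Lagrangian $|D_t\phi|^2+\frac12|U|^2-e$, where
\[
e=|D\phi|^2+\tfrac12B^2+V,
\]
gives the Abelian Higgs equations
\begin{equation}\tag{W}\label{W}
D_t^2\phi=D\cdot D\phi+\beta w\phi,\qquad \partial_tU=-\nabla B+2J^\perp,\qquad \curl U=2J_0 .
\end{equation}
They conserve the energy $\mathsf E=\int(|D_t\phi|^2+\frac12|U|^2+e)$. The time-dependent Ginzburg--Landau equations of superconductivity are
\begin{equation}\tag{P}\label{P}
D_t\phi=D\cdot D\phi+\beta w\phi,\qquad U=-\nabla B+2J^\perp .
\end{equation}
For these we set $\mathsf E=\int e$, and then $\frac{d}{dt}\mathsf E=-\int(2|D_t\phi|^2+|U|^2)$. A \emph{solution} is a smooth finite-energy solution which obeys the corresponding energy identity; see \cite{BM,DS} for global existence. Its flux $n$ is defined by $2\pi n=\int(B+\curl J)$, which equals $\int B$ for decaying fields.

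\subsection{Limit problems and main results}

Fix $0<\beta<1$ and let $\e=1/R$, with $R$ as in \eqref{eq:static}. Given a time exponent $\alpha$, we evaluate every gauge-invariant quantity of the solution at $(\e^{-\alpha}t,\e^{-1}x)$ and keep its name. We define
\[
u=\e^{1-\alpha}U,\qquad \cH=\e\,(\mathsf E-2\pi\sqrt\beta\,n).
\]
The norm $\|\cdot\|$ is that of $L^2(\RR^2)$ in the rescaled variable $x$.

Throughout, $(\Omega_t)_{0\le t\le T}$ is a smooth family of bounded, smooth, simply connected domains, with indicator function $\chi$, outer normal $\nu$, and boundary curvature $H$. All limit fields are assumed smooth up to the boundary. A \emph{capillary drop} solves
\begin{gather}
\beta(\partial_tv+v\cdot\nabla v)+\nabla\varpi=0,\qquad \dv v=\curl v=0\qquad\text{in }\Omega_t,\label{eq:Euler}\\
\varpi=s_\beta H\ \text{ on }\partial\Omega_t,\qquad \partial\Omega_t\text{ has normal velocity }v\cdot\nu,\qquad |\Omega_t|=\pi.\label{eq:BC}
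\end{gather}
Smooth data give a smooth local solution \cite{SZ}. The constant $s_\beta$ is recalled in \eqref{eq:s}. Set
\[
\Delta_0(t)=\|1-\rho-\chi\|+\|B-\sqrt\beta\,\chi\|,\qquad \Delta_1(t)=\|u-\sqrt\beta\,\chi v\|.
\]
Our principal result is that a giant vortex moves as such a drop.

\begin{Theorem}\label{thm:drop}
Let $\alpha=\frac32$, and let $(\Omega_t,v,\varpi)$ solve \eqref{eq:Euler}, \eqref{eq:BC} on $[0,T]$. There are $C,c>0$, depending only on $\beta$ and this solution, with the following property. Let $n\ge1$ and $0\le\vartheta\le1$. Every solution of \eqref{W} with flux $n$ such that
\[
\Delta_0(0)+\Delta_1(0)\le\vartheta,\qquad \cH\le s_\beta|\partial\Omega_0|+\frac\beta2\int_{\Omega_0}|v(0)|^2+\vartheta
\]
satisfies
\[
\sup_{0\le t\le T}\bigl(\Delta_0(t)+\Delta_1(t)\bigr)\le C(\vartheta+\e)^c .
\]
\end{Theorem}

The drop need not be close to a disc, $T$ need not be small, and nothing is assumed about the zeros of $\phi$. The range of $\beta$ is the natural one: $s_1=0$ by \cite{AS}, and for $\beta>1$ the symmetric $n$-vortex is unstable when $n\ge2$ \cite{GS}. In the original units, small oscillations of the limiting drop have Rayleigh's frequencies $\omega_j^2=s_\beta\,j(j^2-1)/(\beta R^3)$.

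The second theorem concerns superconductors. The \emph{Hele-Shaw flow} with surface tension (see \cite{ES} for local existence) consists of \eqref{eq:BC} and
\begin{equation}\label{eq:HS}
\beta v+\nabla\varpi=0,\qquad \dv v=0\qquad\text{in }\Omega_t .
\end{equation}

\begin{Theorem}\label{thm:HS}
Let $\alpha=3$, and let $(\Omega_t,v,\varpi)$ solve \eqref{eq:HS}, \eqref{eq:BC} on $[0,T]$. There are $C,c>0$ such that, for $n\ge1$ and $0\le\vartheta\le1$, every solution of \eqref{P} with flux $n$, $\Delta_0(0)\le\vartheta$, and $\cH(0)\le s_\beta|\partial\Omega_0|+\vartheta$ satisfies
\[
\sup_{0\le t\le T}\Delta_0(t)+\|\Delta_1\|_{L^2(0,T)}\le C(\vartheta+\e)^c .
\]
\end{Theorem}

When the energy exceeds $2\pi\sqrt\beta\,n$ by a multiple of $n$, the wall moves at relativistic speed and its tension is negligible. A \emph{bag} is a field $\bar F=(\bar B,\bar U)$ with $\bar B>|\bar U|$ and $\int_{\Omega_t}\bar B=\pi\sqrt\beta$ such that, with $\h=(\bar B^2-|\bar U|^2)^{1/2}$,
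\begin{equation}\label{eq:bag}
\begin{gathered}
\partial_t\bar B+\dv\bar U=0,\quad \partial_t\bar U+\nabla\bar B=0,\quad\curl\bar U=0,\quad \h>\sqrt\beta\quad\text{in }\Omega_t,\\
\h=\sqrt\beta\ \text{ and }\ \partial_\nu\h<0\ \text{ on }\partial\Omega_t,\qquad \partial\Omega_t\text{ has normal velocity }\bar U\cdot\nu/\bar B .
\end{gathered}
\end{equation}
This is the planar version of Christodoulou's hard-phase model \cite{Chr}, with the Taylor sign condition. Its local theory in three space dimensions is due to Miao, Shahshahani, and Wu \cite{MSW}.

\begin{Theorem}\label{thm:bag}
Let $\alpha=1$, let $(\Omega_t,\bar F)$ solve \eqref{eq:bag} on $[0,T]$, and put
\[
\Delta(t)=\|D_t\phi\|+\|D\phi\|+\|w-\chi\|+\|(B,U)-\chi\bar F\|.
\]
There is a constant $C$, independent of $n$, such that every solution of \eqref{W} with flux $n\ge1$ and $\Delta(0)\le\vartheta\le1$ satisfies $\sup_{[0,T]}\Delta\le C\vartheta^{1/4}$.
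\end{Theorem}

The hypotheses on the data can always be met.

\begin{Proposition}\label{prop:data}
For every limit solution in Theorems \ref{thm:drop}--\ref{thm:bag} and all large $n$, there are smooth initial data of flux $n$ which satisfy the hypotheses with $\vartheta=O(\e^{1/2})$. They are in the vacuum outside a compact set, and for \eqref{W} they obey the Gauss law.
\end{Proposition}

\subsection{Overview of the proof}

We compare the solution with the limit through a relative energy. The use of an extended normal field for this purpose follows Fischer--Hensel \cite{FH} and Fischer--Laux--Simon \cite{FLS}; see also \cite{GLT} for Korteweg fluids and \cite{Ser} for point vortices. From \cite{AS,CHMO} we need only the planar layer.

\medskip\noindent\emph{A sharp square completion.}
Bogomolny's identity \cite{Bog} compares $B$ with a multiple of $1-\rho^2$. We compare it instead with the function $g(\rho)$ which expresses the magnetic field of the planar layer in terms of its Higgs field. The energy becomes a flux term, a scalar Modica--Mortola energy with surface tension exactly $s_\beta$, and two squares (Section \ref{sec:layer}). The scalar energy is positive because $\beta<1$.

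\medskip\noindent\emph{The position of the wall.}
No sign condition is imposed on the pressure of the drop, so the displacement of the wall has to be absorbed. Section \ref{sec:rel} bounds it by a small multiple of the relative energy plus the square of a weak norm. Flux conservation propagates that norm.

\medskip\noindent\emph{The stress tensor.}
The stress differs from the capillary stress by terms which are \emph{linear} in the deviation from the layer, and \eqref{W} has no dissipation to control them. In Section \ref{sec:stress} we cancel them by testing the equations with explicit functions of $\rho$. These multipliers grow logarithmically in both phases. Truncating at $\rho=\delta$ and $\rho=1-\delta$ costs a factor $\log(1/\delta)$, which Gronwall's inequality can just tolerate.

\medskip\noindent\emph{Conclusion.}
Section \ref{sec:ineq} combines these estimates. Section \ref{sec:bag} treats the bag by a pointwise inequality for a spacetime current, and Section \ref{sec:proofs} completes the proofs.

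\section{Conservation laws}

This section uses unscaled variables. For $j=0,1,2$ put $p_j+ik_j=(\bar\phi/\rho)D_j\phi$, where $\bar\phi/\rho$ means $1$ on $\{\phi=0\}$. With $\p=(p_1,p_2)$ and $\kk=(k_1,k_2)$ we have $|D\phi|^2=|\p|^2+|\kk|^2$, $J_j=\rho k_j$, and $p_j=\partial_j\rho$ a.e. Define the spacetime vector fields
\[
F=(B,U),\qquad \cJ=2\bigl(\p^\perp\cdot\kk,\ (p_0\kk-k_0\p)^\perp\bigr).
\]

\begin{Lemma}\label{lem:flux}
Let $\gamma$ be Lipschitz, piecewise $C^1$, and affine near $0$. Then $F_\gamma=\gamma(\rho^2)F-\gamma'(\rho^2)\cJ$ is divergence-free in spacetime. If $\gamma(1)=0$, its time component has integral $2\pi n\gamma(0)$.
\end{Lemma}

\begin{proof}
Regard $(J_0,J)$ as a one-form $\mathsf J$. Off the zeros, $d(\mathsf J/\rho^2)=-dA$, and everywhere $d\mathsf J=2p\wedge k-\rho^2dA$. Hence $F_\gamma$ is dual to the closed form $\gamma(0)\,dA+d\bigl((\gamma(0)-\gamma)\mathsf J/\rho^2\bigr)$. For $\gamma=w$ the current is integrable and its time component is $B+\curl J$, so $n$ is conserved. If $\gamma(1)=0$, the time component of $F_\gamma-\gamma(0)F_w$ is integrable and is the curl of a field bounded by $C|w||\kk|\in L^1$. Its integral therefore vanishes.
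\end{proof}

We write $F_w=wF+\cJ=(\mu,\N)$, and we introduce the momentum density and the scalar stress
\[
\M=BU-2\re(\overline{D_t\phi}\,D\phi),\qquad \Sigma=2(\p\otimes\p+\kk\otimes\kk).
\]
From $[D_1,D_2]=-iB$ one obtains, for any pair $(\phi,A)$,
\[
\dv\Sigma+\nabla\bigl(\tfrac12B^2-|D\phi|^2-V\bigr)=2\re\bigl(\overline{(D\cdot D\phi+\beta w\phi)}\,D\phi\bigr)-B(-\nabla B+2J^\perp).
\]
Inserting the equations gives the usual momentum balances
\begin{align}
\partial_t\M+\dv(\Sigma+U\otimes U)+\nabla\bigl(|D_t\phi|^2-|D\phi|^2+\tfrac12B^2-\tfrac12|U|^2-V\bigr)&=0\quad\text{for \eqref{W}},\label{eq:momW}\\
\M+\dv\Sigma+\nabla\bigl(\tfrac12B^2-|D\phi|^2-V\bigr)&=0\quad\text{for \eqref{P}}.\label{eq:momP}
\end{align}

\section{The planar interface and a sharp square completion}\label{sec:layer}

\subsection{The transition layer}

We quote the following facts from \cite{CHMO} and \cite[Theorems 1.2 and 3.3, Lemmas 3.4 and 6.1, Proposition 7.1]{AS}. Dots denote $d/dy$. There is a solution on $\RR$ of
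\[
\ddot\Phi=\Gamma^2\Phi-\beta\Phi(1-\Phi^2),\qquad\ddot\Gamma=2\Gamma\Phi^2,\qquad \dot\Phi^2+\tfrac12\dot\Gamma^2=\Gamma^2\Phi^2+V(\Phi),
\]
with $0<\Phi<1$, $\dot\Phi>0$, $\Gamma>0$, and $-\sqrt\beta<\dot\Gamma<0$. As $y\to-\infty$, the function $\Gamma+\sqrt\beta\,y$ and its derivatives are $O(e^{-cy^2})$, and
\begin{equation}\label{eq:left}
\frac{\dot\Phi}{\Phi}=\sqrt\beta\,|y|+\frac{1-\sqrt\beta}{2|y|}+O(|y|^{-3}).
\end{equation}
As $y\to+\infty$, $\Gamma$ and $1-\Phi$ are asymptotic to positive multiples of $e^{-\sqrt2y}$ and $e^{-\sqrt{2\beta}y}$, and these asymptotics may be differentiated. With $e_\beta=\dot\Phi^2+\frac12\dot\Gamma^2+\Gamma^2\Phi^2+V(\Phi)$,
\begin{equation}\label{eq:s}
s_\beta=\lim_{Y\to\infty}\Bigl(\int_{-Y}^\infty e_\beta\,dy-\beta Y\Bigr)=\int_\RR(e_\beta+\sqrt\beta\,\dot\Gamma)\,dy .
\end{equation}

We regard functions of $y$ as functions of $\rho=\Phi(y)\in(0,1)$, and primes denote $d/d\rho$. Define
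\[
P=\dot\Phi,\qquad g=-\dot\Gamma,\qquad q=\Gamma\Phi/P,\qquad a=1-q^2,\qquad W=V-\tfrac12g^2 .
\]
The equations give $g'=-2\rho q$ and $W=aP^2$. The inequality $q<1$ below is the planar counterpart of one used by Gustafson and Sigal \cite{GS} for radial vortices.

\begin{Lemma}\label{lem:layer}
On $0<\rho<1$ we have $0<q<1$ and
\[
a\simeq\frac1{1+|\log\rho|},\qquad W\simeq\rho^2(1-\rho)^2,\qquad|y\dot a|\lesssim1 .
\]
Moreover $s_\beta=\int_0^12aP\,d\rho>0$.
\end{Lemma}

\begin{proof}
Put $X=P-\Gamma\Phi$ and $Y=\sqrt\beta\,w-g$. The first integral reads $2X(P+\Gamma\Phi)=Y(\sqrt\beta\,w+g)$, so $X$ and $Y$ have the same sign. Also $\dot Y=2\Phi\bigl((1-\sqrt\beta)P-X\bigr)$, so $\dot Y>0$ wherever $Y\le0$. If $Y(y_0)\le0$, then $Y$ would be negative and increasing on $(-\infty,y_0)$, contrary to $Y(-\infty)=0$. Hence $X>0$, that is, $q<1$.

On the left, \eqref{eq:left} gives $|\log\rho|\simeq y^2$, $P\simeq|y|\rho$, and $1-q\simeq y^{-2}$. On the right, $P\simeq1-\rho$, and $q$ decays exponentially since $\beta<1$. This proves the estimates for $a$ and $W$. Next,
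\[
\dot q=a\Gamma-(g-\beta qw)\Phi/P
\]
is $O(|y|^{-1})$ on the left and bounded on the right. Thus $y\dot a=-2yq\dot q$ is bounded. Finally $e_\beta=2P^2+g^2$, so $e_\beta-\sqrt\beta\,g=2aP^2+\frac d{dy}\bigl((\sqrt\beta-g)\Gamma\bigr)$. Integration gives the formula for $s_\beta$.
\end{proof}

\subsection{The square completion}

Let $0<\delta\le\delta_0$, with $\delta_0=\delta_0(\beta)$ small, and put
\[
L=\log(1/\delta),\qquad I=[\delta,1-\delta].
\]
We modify $g$, keeping its name. It is unchanged on $[\delta,1)$, it is zero on $[1,\infty)$, and
\[
g=\sqrt\beta-\bar q\rho^2\quad\text{on }[0,\delta),\qquad \bar q=\delta^{-2}\int_0^\delta2\rho q\,d\rho .
\]
Accordingly $q=-g'/(2\rho)$, $a=1-q^2$, and $W=V-\frac12g^2$ are now defined on $[0,\infty)$. By Lemma \ref{lem:layer}, $1-\bar q\simeq L^{-1}$. On $[0,\delta)$ we have $2W=(\bar q-\sqrt\beta)\rho^2(\sqrt\beta\,w+g)$. Therefore
\begin{equation}\label{eq:aW}
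a\gtrsim L^{-1},\qquad W\simeq\rho^2(1-\rho)^2,\qquad 0\le g\lesssim(1-\rho)_+\qquad(\rho\ge0).
\end{equation}
Here and below all constants are independent of $\delta$, $n$, and $\vartheta$. Define
\[
\Psi(\rho)=\int_{I\cap[\rho,\infty)}2aP,\qquad\psi=\Psi/\Psi(0)\in[0,1].
\]
Since $aP\le\sqrt W$ for the layer, $\Psi(0)=s_\beta+O(\delta^2)$ and $\psi(1-\psi)\lesssim\rho^2(1-\rho)^2$. The functions $g$ and $\psi$ are uniformly Lipschitz, so
\begin{equation}\label{eq:compare}
|g-\sqrt\beta\,\psi|+|w-\psi|+|1-\rho-\psi|\lesssim\rho|1-\rho| .
\end{equation}

For a solution we evaluate these functions at $\rho=|\phi|$, and we set
\[
S=\kk-q\p^\perp,\qquad b=B-g,\qquad e_*=a|\p|^2+W+|S|^2+\tfrac12b^2 .
\]
Expanding the squares gives $e=e_*+gB+2q\,\p^\perp\cdot\kk$. By Lemma \ref{lem:flux}, the last two terms have unscaled integral $2\pi\sqrt\beta\,n$. In rescaled variables this says
\begin{equation}\label{eq:square}
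\cH=\e^{-1}\int e_*+\e^{-1}\|D_t\phi\|^2+\tfrac12\|u\|^2\quad\text{for \eqref{W}},\qquad \cH=\e^{-1}\int e_*\quad\text{for \eqref{P}},
\end{equation}
where $\alpha=\frac32$ and $\alpha=3$, respectively.

Until the end of Section \ref{sec:ineq} we assume the hypotheses of Theorem \ref{thm:drop} or \ref{thm:HS}, so that $0\le\cH\lesssim1$. Put
\[
\hat\mu=\beta^{-1/2}\mu,\quad\hat\N=\beta^{-1/2}\e^{1-\alpha}\N,\quad\hat\M=\e^{1-\alpha}\M,\quad\cK=1+\|u\|+\e^{1-\alpha}\|D_t\phi\| .
\]
Then $\partial_t\hat\mu+\dv\hat\N=0$.

\begin{Lemma}\label{lem:apriori}
For \eqref{W} we have $\cK\lesssim1$, and for \eqref{P} we have $\int_0^T\cK^2\lesssim1$. At every time, and for every fixed disc $K$,
\begin{gather}
\|\p\|^2+\|\kk\|^2+\|b\|^2+\|\rho(1-\rho)\|^2+\textstyle\int\psi(1-\psi)\lesssim\e,\label{eq:apriori}\\
\|\hat\mu-\psi\|_{L^1(K)}+\|g^2-\beta\psi\|_{L^1(K)}\lesssim\e^{1/2},\quad
\|\beta\hat\N-gu\|_{L^1}+\|\hat\M-gu\|_{L^1}\lesssim\e^{1/2}\cK.\label{eq:replace}
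\end{gather}
\end{Lemma}

\begin{proof}
The bounds on $\cK$ follow from \eqref{eq:square} and, for \eqref{P}, from $\frac d{dt}\cH=-\|u\|^2-2\e^{-4}\|D_t\phi\|^2$. The last three terms of \eqref{eq:apriori} are controlled by \eqref{eq:square} and \eqref{eq:aW}. The same completion with $g$ replaced by $\sqrt\beta\,w$ has $q=\sqrt\beta$, $a=1-\beta$, and $W=0$. It controls $\p$ and $\kk$. Now \eqref{eq:replace} follows from \eqref{eq:compare}, \eqref{eq:apriori}, and the Cauchy--Schwarz inequality.
\end{proof}

\section{The relative energy}\label{sec:rel}

Let $d$ be the signed distance to $\partial\Omega_t$, negative inside, and let $\bar d=\min(|d|,1)$. Fix $r_0\in(0,1)$ so that normal coordinates exist on $\{|d|<3r_0\}$. There we put $\nu=\nabla d$ and $\tau=\nu^\perp$. Choose smooth even cutoffs $\eta,\zeta_0$ with values in $[0,1]$ as follows. The function $\eta$ is supported in $[-r_0,r_0]$ and equals $1$ exactly at $0$. The function $\zeta_0$ is supported in $(-2r_0,2r_0)$ and equals $1$ on $[-r_0,r_0]$. Set $\xi=\eta(d)\nu$, so that $\dv\xi=H$ on $\partial\Omega_t$.

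Extend $\varpi$ and $v$ smoothly to $[0,T]\times\RR^2$, with compact support in a large open disc $K$ containing all the sets $\{d\le3r_0\}$. By extending a stream function we keep $\dv v=0$.

The relative energy density is
\[
\fe=e_*+\Psi'(\rho)\,\xi\cdot\p .
\]
If $\rho\notin I$ or $|d|\ge r_0$, then $\fe=e_*\gtrsim L^{-1}(|\p|^2+|\kk|^2)$. If $\rho\in I$ and $|d|<2r_0$, put $\rr=\p-P\nu$. Then
\begin{equation}\label{eq:coercive}
\fe=\eta a|\rr|^2+(1-\eta)a(|\p|^2+P^2)+|S|^2+\tfrac12b^2\ge\tfrac12a|\rr|^2+|S|^2+\tfrac12b^2 .
\end{equation}
Since $\p=\e\nabla\rho$ and $|\Psi'||\p|\le e_*$, we have everywhere
\begin{equation}\label{eq:tilt}
0\le\mathfrak t:=|\nabla\psi|+\xi\cdot\nabla\psi\lesssim\fe/\e .
\end{equation}
Let $z=u-gv$ and define
\[
\begin{aligned}
\cE&=\e^{-1}\textstyle\int\fe+\e^{-1}\|D_t\phi\|^2+\frac12\|z\|^2,&\cI&=\textstyle\int(\frac\beta2\hat\mu|v|^2-\hat\M\cdot v),&\cZ&=0&&\text{for \eqref{W}},\\
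\cE&=\e^{-1}\textstyle\int\fe,&\cI&=0,&\cZ&=\|z\|^2&&\text{for \eqref{P}}.
\end{aligned}
\]
We also need
\[
\cF=\cH+\cI-s_\beta\int\hat\mu\dv\xi,\qquad
\cD=\sup_{\varphi\in C_c^1(K),\ |\nabla\varphi|\le1}\int(\hat\mu-\chi)\varphi,\qquad
\cV=\int|\psi-\chi|\,\bar d .
\]
The functions $\cF$ and $\cD$ are continuous in $t$ and \emph{do not depend on $\delta$}. By \eqref{eq:square}, \eqref{eq:replace}, and an integration by parts,
\begin{equation}\label{eq:EF}
|\cE-\cF|\lesssim\e^{1/2}+\delta^2,\qquad\cE+\cD\lesssim1 .
\end{equation}

\begin{Lemma}\label{lem:volume}
For every $\theta>0$ there is $C_\theta$ such that $\cV\le\theta\cE+C_\theta(\cE^2+\cD^2+\e)$.
\end{Lemma}

\begin{proof}
Fix a small $r\in(0,r_0)$. By \eqref{eq:replace}, $|\int(\psi-\chi)\varphi|\le C_\varphi(\cD+\e^{1/2})$ for $\varphi\in C^1_c(K)$.

\emph{Away from the wall.} By \eqref{eq:tilt}, $\int_{|d|>r}|\nabla\psi|\le C_r\cE$. On the exterior domain $\{d>r\}$ we apply the Sobolev inequality to $\psi\in W^{1,1}$. On $\{d<-r\}$ we apply the Sobolev--Poincar\'e inequality to $1-\psi$, subtracting its mean against a fixed bump function. Since $|\psi-\chi|=(\psi-\chi)^2+\psi(1-\psi)$, we obtain
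\begin{equation}\label{eq:far}
\mathcal O:=\int_{|d|>r}|\psi-\chi|\le C_r(\cE^2+\cD^2+\e).
\end{equation}

\emph{Near the wall.} Use coordinates $(\sigma,l)$, where $\sigma$ is arclength on $\partial\Omega_t$ and $l=d$. The area element is $(1+Hl)\,dl\,d\sigma$. Define the height $\mathsf y(\sigma)=\int_{-r}^r(\psi-\chi)\,dl$. Expanding the double integral verifies that
\[
\int_{-r}^r|\psi-\chi||l|\,dl=\frac12\mathsf y^2+\iint_{-r<l<l'<r}(1-\psi(l))\psi(l')\,dl\,dl' .
\]
We have $\psi(l')\le\psi(l)+\int_{-r}^r(\partial_l\psi)_+$ and $(\partial_l\psi)_+\le\mathfrak t$. Hence
\begin{equation}\label{eq:near}
\cV\le\mathcal O+C(\sup\mathsf y^2+\e+r^2\cE).
\end{equation}

Let $\Lambda$ be an arc of length $r$ and $Q=\Lambda\times(-r,r)$. Integration by parts in $l$ gives $|\int_Q\xi\cdot\nabla\psi|\le Cr$, so $\int_Q|\nabla\psi|\le C(\cE+r)$. Moreover
\[
|\tau\cdot\nabla\psi|^2\le2|\nabla\psi|\bigl(|\nabla\psi|-|\partial_l\psi|\bigr)\le2|\nabla\psi|\,\mathfrak t .
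\]
Thus the oscillation of $\mathsf y$ on $\Lambda$ is at most $C\sqrt{(\cE+r)\cE}$. Take a bump $\varphi_1\ge0$ on $\Lambda$ with integral one. Testing $\psi-\chi$ with $\varphi_1(\sigma)\zeta_0(l)/(1+Hl)$ gives $|\int\varphi_1\mathsf y\,d\sigma|\le C_r(\cD+\e^{1/2}+\mathcal O)$. Since $\mathcal O\le C_r$, it follows that
\[
\sup\mathsf y^2\le Cr\cE+C_r(\cE^2+\cD^2+\e).
\]
Insert this and \eqref{eq:far} in \eqref{eq:near}, and choose $r$ small.
\end{proof}

\section{Virial identities and the stress tensor}\label{sec:stress}

In this section the indices $1,2$ refer to the frame $(\nu,\tau)$. Put
\[
\lambda_1=\nu\cdot\partial_\nu v=-\tau\cdot\partial_\tau v,\qquad\lambda_2=\nu\cdot\partial_\tau v+\tau\cdot\partial_\nu v,\qquad Z=\zeta_0(d)(\lambda_1\nu+\lambda_2\tau).
\]
The following is the main estimate of the paper.

\begin{Proposition}\label{prop:stress}
For $0\le t_0\le t_1\le T$,
\[
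\Bigl|\int_{t_0}^{t_1}\!\!\int\bigl(\e^{-1}\nabla v:\Sigma-\Psi(\rho)\dv Z\bigr)\Bigr|\lesssim L\Bigl(\int_{t_0}^{t_1}\cE+\e^{1/2}\Bigr).
\]
\end{Proposition}

Call a function $N$ on the tube $\{|d|<2r_0\}$ \emph{negligible} if, for every smooth $\zeta(t,x)$ supported in the tube and all $t_0\le t_1$,
\[
\e^{-1}\Bigl|\int_{t_0}^{t_1}\!\!\int\zeta N\Bigr|\le C_\zeta L\Bigl(\int_{t_0}^{t_1}\cE+\e^{1/2}\Bigr).
\]
In particular, $N$ is negligible if $|N|\lesssim L\fe$.

\subsection{The multipliers}

For $\rho=\Phi(y)\in I$ define
\[
m=yP,\qquad\kappa=\Gamma+yg,\qquad f=2y\Gamma\Phi^2=2\rho qm,\qquad h=g\kappa+2yW .
\]
The first two are the variations of the Higgs and gauge fields which restore the layer after an area-preserving stretch. Extend these functions continuously to $[0,\infty)$. On $[0,\delta]$ let $m$ be a multiple of $\rho$, and let $\kappa,f,h$ be multiples of $\rho^2$. On $[1-\delta,\infty)$ let all four be multiples of $(1-\rho)_+^2$. Put
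\[
\ell=m/\rho,\qquad\Theta(\rho)=-\int_{I\cap[\rho,\infty)}q(\varrho)\varrho^{-1}\,d\varrho .
\]

On $I$ we have $y_-^2+y_+\lesssim L$, $m'=1+y\dot P/P$, $a'm=y\dot a$, and $\kappa'=-2\rho qy$. The function $\Gamma+yg$ of the untruncated layer vanishes at $y=\pm\infty$. The tail asymptotics and Lemma \ref{lem:layer} therefore give
\begin{equation}\label{eq:mult}
\begin{aligned}
&|m'|+|\ell|\lesssim L,\qquad|a'm|+|\kappa'|+|\rho\kappa/P|\lesssim1&&\text{on }I,\\
&|\kappa|+|h|\lesssim\sqrt L\,\delta^2&&\text{at }\rho=\delta,\\
&|m|+|f|\lesssim L\delta,\qquad|\kappa|\lesssim\delta,\qquad|h|\lesssim L\delta^2&&\text{at }\rho=1-\delta .
\end{aligned}
\end{equation}
On all of $[0,\infty)$, the functions $m$, $f/\rho$, $\rho\Theta$, and $\kappa'$ are bounded, $|m'|+|\ell|\lesssim L$, and
\begin{equation}\label{eq:mult2}
|\kappa|+|h|+|\kappa'|g\lesssim L\rho|1-\rho| .
\end{equation}

\begin{Lemma}\label{lem:virial}
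The following functions are negligible:
\begin{gather*}
N_1=2m'|\p|^2+2\ell|\kk|^2+mV',\qquad N_2=\kappa'Bp_1-2\rho\kappa k_2,\\
N_3=fB-\rho^{-1}f'\,\p^\perp\cdot\kk,\qquad N_4=-h'p_1,\qquad N_5=\mathbf 1_I(\rho)\,q\,\p\cdot\kk .
\end{gather*}
\end{Lemma}

\begin{proof}
The identities $N_3=-\e\curl(f\kk/\rho)$ and $N_4=-\e\,\nu\cdot\nabla h$ hold for any fields. For \eqref{W}, take the real part of the Higgs equation multiplied by $2\ell\bar\phi$, the product of Amp\`ere's law with $\kappa\nu$, and the imaginary part of the Higgs equation multiplied by $\Theta\bar\phi$. These multipliers are locally Lipschitz, also at zeros of $\phi$. After rescaling we find
\begin{align*}
N_1&=2\e\dv(m\p)+\bigl[-2\e^{3/2}\partial_t(mp_0)+2m'p_0^2+2\ell k_0^2\bigr],\\
N_2&=\e\,\nu\cdot\nabla(\kappa B)+\bigl[\e^{3/2}\nu\cdot\partial_t(\kappa U)-\kappa'p_0\,U\cdot\nu\bigr],\\
N_5&=\e\dv(\Theta J)+\bigl[-\e^{3/2}\partial_t(\Theta J_0)+\mathbf 1_I\,q\,p_0k_0\bigr].
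\end{align*}
By Lemma \ref{lem:apriori} and \eqref{eq:mult2}, every differentiated quantity in these five formulas is $O(L\e^{1/2})$ in $L^1(K)$. After integration by parts, the terms containing them are negligible. The terms quadratic in $(p_0,k_0)$ are $O(L|D_t\phi|^2)$ and so are negligible. Since $U=\e^{1/2}(z+gv)$, \eqref{eq:mult2} also gives
\[
\e^{-1}\int|\kappa'p_0U|\lesssim\e^{-1/2}\|D_t\phi\|\bigl(\|z\|+L\|\rho(1-\rho)\|\bigr)\lesssim\cE+L\e^{1/2}.
\]
For \eqref{P} the three brackets are replaced by $-2mp_0$, $\kappa U\cdot\nu$, and $-\Theta J_0$. These are $O(\e^2\cK)$ in $L^1(K)$ and are negligible as well.
\end{proof}

\subsection{Cancellation of the linear terms}

In the tube we have $\nabla v:\Sigma=\lambda_1\Sigma_1+\lambda_2\Sigma_2$, where
\[
\Sigma_1=2(p_1^2-p_2^2+k_1^2-k_2^2),\qquad\Sigma_2=2(p_1p_2+k_1k_2).
\]

\begin{Lemma}\label{lem:algebra}
The functions
\[
\cQ_1=N_1+N_2+N_3+N_4-\Sigma_1-\Psi'p_1,\qquad\cQ_2=\Sigma_2+\Psi'p_2-2N_5
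\]
satisfy $|\cQ_1|+|\cQ_2|\lesssim L\fe$ almost everywhere in the tube.
\end{Lemma}

\begin{proof}
\emph{The case $\rho\in I$.} Here $\Psi'=-2aP$, and $|\rr|^2\lesssim L\fe$ by \eqref{eq:aW} and \eqref{eq:coercive}. Substituting $k_1=S_1-qp_2$ and $k_2=S_2+qp_1$ gives
\[
\cQ_2=2ar_1r_2+2S_1S_2-4qS_2r_2=O(L\fe).
\]
For fixed $\rho$, $\cQ_1$ is a quadratic polynomial in $(p_1,p_2,k_1,k_2,B)$. We claim that it vanishes together with its gradient at the point $(P,0,0,qP,g)$, which corresponds to the layer. The derivatives in $p_2$ and $k_1$ clearly vanish there. Using $qP=\Gamma\Phi$ and $\dot m=P+y\dot P$, the other derivatives at that point are
\begin{align*}
\partial_B\cQ_1&=\dot\kappa+f,\\
\Phi\,\partial_{k_2}\cQ_1&=4\Gamma\Phi(m+\Phi)-2\Phi^2\kappa-\dot f,\\
P\,\partial_{p_1}\cQ_1&=4m\dot P+2W+g\dot\kappa-\Gamma\dot f-\dot h .
\end{align*}
All three vanish, because $\dot g=-2\Gamma\Phi^2$ and $W=P^2-\Gamma^2\Phi^2$ give
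\begin{gather*}
\dot\kappa=-2y\Gamma\Phi^2,\qquad\dot f=2\Phi^2(\Gamma-yg)+4m\Gamma\Phi,\\
\dot h=g\dot\kappa-2\Gamma\Phi^2\kappa+2W+4m\dot P+4yg\Gamma\Phi^2-4m\Gamma^2\Phi .
\end{gather*}
The value of $\cQ_1$ at the same point is
\[
2P\dot m+2m\Gamma^2\Phi+mV'-2\Gamma^2\Phi^2+(g\dot\kappa-\Gamma\dot f-\dot h)=m\bigl(2\Gamma^2\Phi+V'-2\dot P\bigr)=0 .
\]
This proves the claim. Hence $\cQ_1$ equals its homogeneous quadratic part evaluated at $(\rr,\,S+q\rr^\perp,\,b)$. From $f=2\rho qm$ and the relation $\partial_{k_2}\cQ_1=0$ we have
\[
2m'+2\ell q^2-qf'/\rho=2am'+a'm,\qquad4\ell q-f'/\rho=2\rho\kappa/P-4q .
\]
Therefore
\begin{align*}
\cQ_1={}&(2am'+a'm)|\rr|^2+2\ell|S|^2+(2\rho\kappa/P-4q)\,S\cdot\rr^\perp+\kappa'br_1\\
&-2a(r_1^2-r_2^2)-2(S_1^2-S_2^2)+4q(S_1r_2+S_2r_1).
\end{align*}
Each term is $O(L\fe)$ by \eqref{eq:coercive} and \eqref{eq:mult}. Note that the large coefficient $m'$ occurs only together with the factor $a$.

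\emph{The case $\rho<\delta$.} Now $\Psi'=N_5=0$, $|\p|+|\kk|\lesssim\sqrt{L\fe}$, and $\rho(1+|B|)\lesssim\sqrt\fe$. Thus $\Sigma_1$ and $\Sigma_2$ are $O(L\fe)$. By \eqref{eq:mult},
\[
|N_2|+|N_4|\lesssim\sqrt L\,\rho(1+|B|)(|\p|+|\kk|)\lesssim L\fe .
\]
The function $\ell=O(L)$ is constant here, and $f=2q_0\ell\rho^2$, where $q_0$ is the value of $q$ at the left endpoint of $I$. Hence
\[
N_1+N_3=2\ell\bigl(a|\p|^2+|S|^2+2(\bar q-q_0)\,\p^\perp\cdot\kk\bigr)+\ell(\rho V'+2q_0\rho^2B).
\]
This is $O(L\fe)$, since both $1-\bar q$ and $1-q_0$ are $O(L^{-1})$.

\emph{The case $\rho>1-\delta$.} Again $\Psi'=N_5=0$. Since $a\simeq1$, we have $\fe\gtrsim|\p|^2+|\kk|^2+B^2+(1-\rho)^2$. By \eqref{eq:mult}, $m',\kappa',f'=O(L)$ and $m,\kappa,f,h'=O(L(1-\rho)_+)$. So every term of $\cQ_1$ and $\cQ_2$ is $O(L\fe)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stress}]
Where $\zeta_0\ne1$ we have $|\Sigma|\lesssim L\fe$. By the two lemmas, $\Sigma_i+\Psi'p_i$ is negligible for $i=1,2$. We test it with $\zeta=\zeta_0\lambda_i$. Up to the allowed error, $\e^{-1}\nabla v:\Sigma$ may then be replaced by $-\e^{-1}\Psi'Z\cdot\p=-Z\cdot\nabla\Psi(\rho)$. An integration by parts finishes the proof.
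\end{proof}

\section{The relative energy inequality}\label{sec:ineq}

Write $\mathsf D=\partial_t+v\cdot\nabla$. The field $Z$ governs the evolution of length and curvature.

\begin{Lemma}\label{lem:curv}
We have $\frac d{dt}|\partial\Omega_t|=-\int\chi\dv Z$, and $\mathsf D\varpi+s_\beta\dv Z=0$ on $\partial\Omega_t$.
\end{Lemma}

\begin{proof}
The flow of $v$ stretches arclength at the rate $\tau\cdot\partial_\tau v=-\lambda_1=-Z\cdot\nu$. This gives the first formula. On the boundary, $\partial_\sigma\nu=H\tau$ and $\partial_\sigma\tau=-H\nu$. The tangent turns at the rate $-\nu\cdot\partial_\tau v$, so
\[
\mathsf DH=-\partial_\sigma(\nu\cdot\partial_\tau v)+H\lambda_1 .
\]
The frame is constant along normals, so $\partial_\sigma(\tau\cdot\partial_\nu v)=-\partial_\nu\lambda_1-2H\lambda_1$. Consequently
\[
\dv Z=\partial_\nu\lambda_1+H\lambda_1+\partial_\sigma\lambda_2=-\mathsf DH .
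\]
Now apply the tangential derivative $\mathsf D$ to $\varpi=s_\beta H$.
\end{proof}

Define the continuous, $\delta$-independent quantity
\[
\cY=|\cF|+\cD^2+\e^{1/2}.
\]

\begin{Proposition}\label{prop:ineq}
There are $C_1\ge1$ and $T_1>0$ such that, for all $\delta\le\delta_0$ and $0\le t_0\le t\le\min(T,t_0+T_1)$,
\begin{equation}\label{eq:main}
\cY(t)+\int_{t_0}^t\cZ\le C_1\Bigl(L\cY(t_0)+\delta+\cY(t)^2+L\int_{t_0}^t\cY\Bigr).
\end{equation}
\end{Proposition}

\begin{proof}
Put
\[
\cG=\cH+\cI-\int(\hat\mu-\chi)\varpi-s_\beta|\partial\Omega_t|=\cF-\int(\hat\mu-\chi)(\varpi-s_\beta\dv\xi).
\]
The function $\varpi-s_\beta\dv\xi$ vanishes on $\partial\Omega_t$. Hence
\begin{equation}\label{eq:GF}
|\cG-\cF|\le C_0\cV+C\e^{1/2}.
\end{equation}

We differentiate $\cG$, writing $\equiv$ for equality up to $O(\e^{1/2}\cK)$ and using \eqref{eq:replace} freely. For $\varphi\in C^1$ supported in $K$, flux conservation gives
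\begin{equation}\label{eq:transport}
\frac d{dt}\int(\hat\mu-\chi)\varphi\equiv\int(\psi-\chi)\,\mathsf D\varphi+\beta^{-1}\int gz\cdot\nabla\varphi .
\end{equation}
For \eqref{W}, $\cH$ is constant. Since $\dv v=0$, testing \eqref{eq:momW} with $v$ gives
\begin{align*}
\frac{d\cI}{dt}&\equiv\int\bigl(g^2v\cdot\partial_tv+gv\cdot(u\cdot\nabla)v-gu\cdot\partial_tv-u\cdot(u\cdot\nabla)v-\e^{-1}\nabla v:\Sigma\bigr)\\
&=-\int\bigl(gz\cdot\mathsf Dv+z\cdot(z\cdot\nabla)v+\e^{-1}\nabla v:\Sigma\bigr).
\end{align*}
For \eqref{P}, \eqref{eq:momP} gives $\int gu\cdot v\equiv\e^{-1}\int\nabla v:\Sigma$. Hence
\[
\frac{d\cH}{dt}\le-\|u\|^2\equiv-\|z\|^2-\int\bigl(gz\cdot v+\e^{-1}\nabla v:\Sigma\bigr).
\]
Let $\cR=\mathsf Dv+\beta^{-1}\nabla\varpi$ for \eqref{W} and $\cR=v+\beta^{-1}\nabla\varpi$ for \eqref{P}. In both cases
\[
\frac{d\cG}{dt}+\cZ\le-\int gz\cdot\cR-\int(\psi-\chi)\,\mathsf D\varpi-\int\bigl(\e^{-1}\nabla v:\Sigma-s_\beta\chi\dv Z\bigr)+C\cE+C\e^{1/2}\cK .
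\]
The residual $\cR$ vanishes on $\Omega_t$. Thus $\int g^2|\cR|^2\lesssim\cV+\e^{1/2}$, and
\[
\Bigl|\int gz\cdot\cR\Bigr|\le\tfrac12\|z\|^2+C(\cV+\e^{1/2}).
\]
Integrate in time and apply Proposition \ref{prop:stress}, with $\Psi=(s_\beta+O(\delta^2))\psi$. The two remaining integrals combine into $-\int(\psi-\chi)(\mathsf D\varpi+s_\beta\dv Z)$, which is $O(\cV)$ by Lemma \ref{lem:curv}. With \eqref{eq:EF} and \eqref{eq:GF} we obtain
\begin{equation}\label{eq:step}
\cE(t)+\frac12\int_{t_0}^t\cZ\le C_0\cV(t)+C(\cE+\cV)(t_0)+C\int_{t_0}^t(L\cE+\cV)+C(L\e^{1/2}+\delta^2).
\end{equation}

Next apply \eqref{eq:transport} to the solution of $\mathsf D\varphi=0$ whose value at time $t$ is any test function in the definition of $\cD$. This gives
\begin{equation}\label{eq:D}
\cD(t)^2\le C\cD(t_0)^2+C(t-t_0)\int_{t_0}^t\|z\|^2+C\e .
\end{equation}
In \eqref{eq:step} use Lemma \ref{lem:volume} with $\theta=1/(2C_0)$, and then add $(C_0C_\theta+1)$ times \eqref{eq:D}. For \eqref{W} we have $\|z\|^2\le2\cE$. For \eqref{P}, the integral of $\|z\|^2=\cZ$ is absorbed on the left when $T_1$ is small. Finally replace $\cE$ by $|\cF|$, using \eqref{eq:EF} and $L\delta^2\le\delta$.
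\end{proof}

\section{The relativistic regime}\label{sec:bag}

In this section $\alpha=1$, and $\la\cdot,\cdot\ra$ is the Minkowski metric $\mathsf g$ of signature $(-++)$. We write $\partial$ and $\Div$ for the spacetime gradient and divergence. Let
\[
Q[Y]=Y\otimes Y-\tfrac12\la Y,Y\ra\mathsf g^{-1},\qquad p=(-p_0,\p),\qquad k=(-k_0,\kk).
\]
Local conservation of energy and \eqref{eq:momW} say that $\mathbf T=Q[F]+2Q[p]+2Q[k]-V\mathsf g^{-1}$ is divergence-free.

Extend $X=\bar F/\h$ to a smooth future-directed unit timelike field. Extend $\h$ smoothly, with $0<\h<\sqrt\beta$ outside $\overline{\Omega_t}$. We take both constant outside a compact set. Put $\varpi=\frac12(\h^2-\beta)$, so that $|\varpi|\simeq\bar d$ by \eqref{eq:bag}. Fix $\h_1\in(\sqrt\beta,1)$ and $c_1\in(1,1/\h_1)$, and set
\[
\omega=(1-c_1\rho^2)_+,\qquad\h_0=\min(\h,\h_1),\qquad G=\h-\h_0(1-\omega),\qquad Y=F-GX .
\]
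With $F_\omega$ as in Lemma \ref{lem:flux}, define the current
\[
\cC=-\mathbf TX-\h_0F_\omega-(\h-\h_0)F+\chi\varpi X .
\]

\begin{Proposition}\label{prop:bag}
The time component of $\cC$ satisfies
\[
\cC^0\gtrsim|Y|^2+|p|^2+|k|^2+(w^2-\omega^2)+\bar d\,|\omega^2-\chi| ,
\]
and $|\cC|+|\Div\cC|\lesssim\cC^0$ almost everywhere.
\end{Proposition}

\begin{proof}
Expanding $F=Y+GX$ gives
\begin{equation}\label{eq:C}
\cC=-\bigl(Q[Y]+2Q[p]+2Q[k]\bigr)X-c_1\h_0\mathbf 1_{\{\omega>0\}}\cJ+\cP X,\qquad\cP=V-\tfrac12G^2+\chi\varpi .
\end{equation}
Rotate the axes so that $X=X^0(1,\upsilon,0)$ at the point considered. Then
\[
-2(Q[p]X)^0=X^0(p_0^2+|\p|^2+2\upsilon p_0p_1).
\]
This is a positive definite form, and it is at least $p_1^2/X^0+X^0p_2^2$. Adding the same bound for $k$ gives $-2\bigl((Q[p]+Q[k])X\bigr)^0\ge|\cJ^0|$. As $c_1\h_0\le c_1\h_1<1$, the first two terms of \eqref{eq:C} control $|Y|^2+|p|^2+|k|^2$.

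Next, $w^2\ge\omega^2$. Outside $\Omega_t$ we have $2\cP=\beta(w^2-\omega^2)+(\beta-\h^2)\omega^2$. Inside, $\h^2-G^2\ge\h_0^2(1-\omega^2)$, and so
\[
2\cP\ge\beta(w^2-\omega^2)+(\h_0^2-\beta)(1-\omega^2).
\]
This proves the lower bound, and also $|\cC|\lesssim\cC^0$.

We turn to the divergence. The term $\chi\varpi X$ produces no boundary measure, since $\varpi=0$ on $\partial\Omega_t$. Let $\partial G$ denote the gradient of $G$ with $\rho$ held fixed. The conservation laws and $\la X,X\ra=-1$ give
\begin{align*}
\Div\cC={}&-\bigl\la Y,\ G(\partial_XX-X\Div X)+\partial G\bigr\ra\\
&+(V-\tfrac12G^2)\Div X-G\la X,\partial G\ra+\chi\Div(\varpi X)+O(\cC^0).
\end{align*}
The difference $G-\h\omega=(\h-\h_0)(1-\omega)$ is supported in $\{\h\ge\h_1\}$, where $1-\omega\lesssim\min(\cP,\sqrt\cP)$. We may therefore replace $G$ by $\h\omega$. With $\cR=\h\,\partial_XX-\h X\Div X+\partial\h$, this yields
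\[
\Div\cC=-\omega\la Y,\cR\ra+\tfrac\beta2(w^2-\omega^2)\Div X+(\chi-\omega^2)\Div(\varpi X)+O(\cC^0).
\]
Maxwell's equations in \eqref{eq:bag} state that $\Div(\h X)=0$ and that the one-form dual to $\h X$ is closed. Contracting its exterior derivative with $X$ gives $\partial_X(\h X)+\partial\h=0$. Hence $\cR=0$ in $\Omega_t$, and $\omega^2|\cR|^2\lesssim\bar d\,|\omega^2-\chi|$ everywhere. Finally $X$ is tangent to the moving boundary, on which $\varpi=0$. Thus $|\Div(\varpi X)|\lesssim\bar d$, and every term is $O(\cC^0)$.
\end{proof}

\section{Initial data and proofs of the main theorems}\label{sec:proofs}

\subsection{Construction of the data}

\begin{proof}[Proof of Proposition \ref{prop:data}]
We use unscaled variables. Let $y$ be the signed distance to $\e^{-1}\partial\Omega_0$, and let $y_*=r_0/\e$. Suppose that smooth functions $\rho,B,U$ are given with the following properties: $\rho=0$ for $y\le-y_*$; $(\rho,B,U)=(1,0,0)$ for $y\ge y_*$; $\int B=2\pi n$; and $\curl U$ is supported in $\{\rho>0\}$. On $\{y>-2y_*\}$, integrate along normals to define
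\[
j=\frac{\tau}{1+\e Hy}\int_y^\infty B\,(1+\e Hy')\,dy' .
\]
Then $\curl j=-B$. Choose a smooth $A$ with $\curl A=B$. The field $A+j$ is curl-free with circulation $2\pi n$, so it is the gradient of a phase $\theta$ defined modulo $2\pi$. The data
\[
\phi=\rho e^{i\theta},\qquad D_t\phi=i\phi\,\frac{\curl U}{2\rho^2}
\]
are smooth, satisfy the Gauss law, and have $\kk=\rho j$. For \eqref{P} only $(\phi,A)$ is needed. It remains to choose $\rho,B,U$. Let $\zeta_1$ be a smooth cutoff equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

For Theorems \ref{thm:drop} and \ref{thm:HS}, cut off the layer on $y_*/2\le|y|\le y_*$. This gives $(\tilde\Phi,\tilde\Gamma)$, exponentially close to $(\Phi,\Gamma)$, equal to $(0,-\sqrt\beta\,y)$ for $y\le-y_*$ and to $(1,0)$ for $y\ge y_*$. Take a bump $B_0$ of integral one supported in $\{d<-2r_0\}$, and put
\[
\rho=\tilde\Phi(y),\qquad B=-\partial_y\tilde\Gamma(y)+c_n\e^2B_0(\e x),\qquad U=\sqrt{\beta\e}\;\zeta_1(y)\,v(0,\e x).
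\]
We have $\sqrt\beta\,|\Omega_0|\e^{-2}=2\pi n$ and $\int(\partial_y\tilde\Gamma+\sqrt\beta\,\mathbf 1_{y<0})\,dy=0$. So the flux condition holds for some $c_n=O(1)$. Integration by parts gives $j=\bigl(\tilde\Gamma+O(\e\int_y^\infty\tilde\Gamma)\bigr)\tau$. Hence in the tube
\[
e-\sqrt\beta\,B=(e_\beta+\sqrt\beta\,\dot\Gamma)(y)+O(\e e^{-c|y|}),
\]
while this density is $O(\e^4)$ further inside and zero further outside. Its integral is $\e^{-1}s_\beta|\partial\Omega_0|+O(1)$ by \eqref{eq:s}. Since $v$ is irrotational in $\Omega_0$, $\curl U$ is $O(\e^{1/2})$ and is supported in $\{0\le y\le1\}$. The kinetic energy is therefore $\e^{-1}\frac\beta2\int_{\Omega_0}|v|^2+O(1)$. Thus the energy hypotheses hold with error $O(\e)$, and the initial distances are $O(\e^{1/2})$.

For Theorem \ref{thm:bag}, extend $\bar F$ smoothly and take
\[
\rho=1-\zeta_1(y+1),\qquad B=c_n\zeta_1(y)\bar B(0,\e x),\qquad U=\zeta_1(y)\bar U(0,\e x),
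\]
where $c_n=1+O(\e)$ fixes the flux. The functions entering $\Delta(0)$ are $O(1)$ on $\{|y|\le1\}$, $O(\e)$ further inside, and zero further outside. Hence $\Delta(0)=O(\e^{1/2})$.
\end{proof}

\subsection{Proofs of the three main theorems}

\begin{proof}[Proof of Theorems \ref{thm:drop} and \ref{thm:HS}]
In rescaled variables $\int e\le\e\cH+\pi\beta$. Thus $\Delta_0\lesssim1$ and $\Delta_1\lesssim\cK$, and we may assume that $\vartheta+\e$ is small.

At $t=0$, \eqref{eq:compare} and Lemma \ref{lem:apriori} show that $\hat\mu-\chi$ is $O(\vartheta+\e^{1/2})$ in $L^1(K)$. For \eqref{W} the same is true of $\hat\M-\beta\chi v$. The energy hypothesis then gives $\cF(0)+\cD(0)\lesssim\vartheta+\e^{1/2}$. Letting $\delta\to0$ in \eqref{eq:EF} gives $\cF\ge-C\e^{1/2}$. Therefore
\[
\cY(0)\lesssim\vartheta+\e^{1/2}.
\]

Put $T_2=\min(T_1,1/(8C_1))$. Suppose that $\cY(t_0)$ is small, and apply \eqref{eq:main} on $[t_0,t_0+T_2]\cap[0,T]$ with the choice $\delta=\cY(t_0)$. As long as $\cY\le1/(2C_1)$, the quadratic term can be absorbed. Gronwall's inequality then gives
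\[
\cY(t)\le2C_1(L+1)\,\delta\,e^{2C_1L(t-t_0)}\le2C_1(L+1)\,\delta^{3/4}\le\delta^{1/2},
\]
provided $\delta$ is below a fixed threshold. Lower that threshold so that $\delta^{1/2}<1/(2C_1)$. By continuity, the bound holds on the whole interval. On this interval \eqref{eq:EF}, Lemma \ref{lem:volume}, and \eqref{eq:main} yield
\[
\cE+\cV\lesssim\delta^{1/2},\qquad\int\cZ\,dt\lesssim L\delta^{1/2}.
\]
Splitting at $|d|=\delta^{1/4}$ gives $\|\psi-\chi\|^2\le\|\psi-\chi\|_{L^1}\lesssim\delta^{1/4}$. Since $\e^{1/2}\le\delta$, \eqref{eq:compare} and \eqref{eq:apriori} now imply
\[
\Delta_0\lesssim\delta^{1/8},\qquad\Delta_1\le\|z\|+C\delta^{1/8}.
\]
Here $\|z\|^2\le2\cE$ for \eqref{W}, and $\|z\|^2=\cZ$ for \eqref{P}.

We repeat this argument $N=\lceil T/T_2\rceil$ times. At every step $\delta\le\cY(0)^{2^{-N}}$, which is below the threshold when $\vartheta+\e$ is small. Both theorems follow, with $c=2^{-N-4}$.
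\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bag}]
We have $F-\chi\bar F=Y+\h_0(\omega-\chi)X$ and $|\omega-\chi|\le c_1|w-\chi|$. Also $\cP\lesssim|w-\chi|^2+\chi|w-\chi|$. By \eqref{eq:C}, $\int\cC^0$ is bounded on $[0,T]$ and is $O(\vartheta)$ at $t=0$. Proposition \ref{prop:bag} and Gronwall's inequality give $\int\cC^0\lesssim\vartheta$ on $[0,T]$. Splitting at $|d|=\vartheta^{1/2}$ gives $\int|\omega^2-\chi|\lesssim\vartheta^{1/2}$. Since
\[
(\omega-\chi)^2\le|\omega^2-\chi|,\qquad(w-\omega)^2\le w^2-\omega^2,
\]
we conclude that $\Delta(t)^2\lesssim\vartheta^{1/2}$.
\end{proof}

\section*{Notation}

\begin{longtable}{@{}>{$}l<{$}p{0.68\textwidth}@{}}
\toprule
\textbf{Symbol}&\textbf{Meaning}\\
\midrule
\e,\ \alpha&Inverse core radius and time exponent.\\
U,\ u,\ z&Rotated electric field, its rescaling, and $u-gv$.\\
\p,\ \kk&Modulus and phase parts of $D\phi$.\\
\mu,\ \N,\ \M,\ \Sigma&Flux density, flux current, momentum density, and scalar stress.\\
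P,\ g,\ q,\ a,\ W,\ \Psi,\ \psi&Functions of $\rho$ built from the planar layer; see Section \ref{sec:layer}.\\
\rr,\ S,\ b&Deviations from the planar layer.\\
\delta,\ L,\ I&Truncation level, $\log(1/\delta)$, and $[\delta,1-\delta]$.\\
\cH,\ \cE,\ \cF&Excess energy, relative energy, and its $\delta$-independent version.\\
\cV,\ \cD&Weighted and weak distances between the core and $\Omega_t$.\\
\bottomrule
\end{longtable}

\end{document}
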